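# Level statistics of pseudointegrable billiards: exact dependence of the compressibility on the genus number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-range level statistics of right-angled polygonal billiards as a function of the genus number $g$. Near the $\varepsilon$-th level we consider smooth windows containing $L$ levels, with $\varepsilon^{2/5+\eta}\le L\ll\varepsilon^{1/2}$. We prove that for almost every such billiard the variance of the level number is asymptotically $\chi=(g+8)/(9g)$ times its Poisson value. The rigidity $\Delta_3(L)$ is then asymptotically at least $\chi L/15$. The statistics thus moves away from the Poisson limit as $g$ grows, but it does not approach the Wigner limit, since $\chi>1/9$. For combs with periodic teeth and odd $n=g-1$ we find instead $\chi=(n^2+6n+3)/(18n)$, which grows without bound. The proof uses a trace formula in which all diffractive contributions are bounded up to times that grow as a power of the wave number.

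## I. Introduction

Long-range correlations in a spectrum are measured by the number variance $\Sigma^2(L)$ and the rigidity $\Delta_3(L)$ of an interval that contains $L$ levels on average. There are two standard cases. (i) Uncorrelated levels (Poisson statistics) have $\Sigma^2=L$ and $\Delta_3=L/15$. (ii) For random matrices (Wigner statistics), both quantities grow like $\ln L$. Intermediate behavior is described by the compressibility $\chi$, the coefficient of $L$ in the variance. It equals 1 in the first case and 0 in the second.

Pseudointegrable billiards, whose classical motion takes place on surfaces of genus $g\ge2$ [1], are the main examples of intermediate statistics. Hlushchuk and Russ [2] computed the spectra of rectangles with rectangular teeth up to $g=101$. They found a drift from Poisson towards Wigner behavior with increasing $g$. Their $\Delta_3$ data still deviated from the Wigner curve at large $g$, which they left as an open problem. They also saw that periodic teeth behave differently from random ones.

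Analytical work has relied on the diagonal approximation [3] to the periodic orbit sum. Biswas [4] evaluated it numerically for an L-shaped billiard. Bogomolny, Giraud and Schmit [5] obtained $\chi$ for right triangles with an angle $\pi/n$. For a rectangle with a barrier, Wiersig [6] found $1/2$ in the symmetric case. Giraud [7], whose use of Siegel–Veech constants is closest to ours, found $1/2+1/q$ for a barrier at position $p/q$. A random matrix description of barrier billiards [8] and extensive numerics for triangles [9] also give a finite compressibility.

In these works, the step from the orbits to the spectrum is heuristic. Diffraction at the corners has been analyzed for individual orbits [10], rigorously in Ref. [11], but the variance involves a number of orbits that diverges with the energy. Rigorous variance asymptotics are known for the flat torus, where there is no diffraction; we take the use of smooth windows from that setting [12].

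In this paper we obtain $\chi$ for every genus number, with the diffractive and off-diagonal terms under control. To our knowledge, the two formulas for $\chi$ are new even at the heuristic level, and no compressibility of a nonintegrable polygon has been proved before.

Section II describes the systems and the published results that we use. Section III states our results. We derive the trace formula in Sec. IV, analyze the periodic orbits in Sec. V and combine the two in Sec. VI.

## II. Systems and Calculations

Let $\Omega$ be a simply connected polygon of area $A$ with horizontal and vertical sides. It has $g-1\ge1$ corners of angle $3\pi/2$ and $g+3$ corners of angle $\pi/2$. Let $E_\alpha$ be the eigenvalues of $-\Delta$ with Dirichlet or with Neumann conditions, and let $\varepsilon_\alpha=AE_\alpha/4\pi$ be the unfolded levels. We consider three classes of systems.

(a) *General polygons.* For a given sequence of corners, there are $g$ free horizontal and $g$ free vertical lengths.

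(b) *Linear families.* We impose homogeneous linear relations among the horizontal lengths and among the vertical lengths, leaving at least $g+2$ free lengths. An example is a rectangle with $N$ teeth of independent positions, widths and heights, which is the continuum version of the random systems of Ref. [2]. It has $g=2N+1$ and $3N+2$ free lengths.

(c) *Periodic combs.* An L-shaped cell is reflected repeatedly in its two outer vertical sides, giving a row of $n$ cells with the common sides removed. We take $n$ odd. Here $g=n+1$.

"Almost every" refers to Lebesgue measure on the free lengths. We write $a\lesssim b$ for $a=O(b)$. Constants may depend on the polygon, the window and a small exponent $\eta>0$.

Four reflected copies of $\Omega$ form a translation surface $X$ of genus $g$ and area $4A$, with $g-1$ cone points. Its quotient by the rotation through $\pi$ is a flat sphere $S$. The double cover $X\to S$ is branched at the $2g+2$ corners. A *saddle connection* is a straight segment between cone points, and a *cylinder* is a maximal band of parallel closed geodesics.

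A cylinder $C$ of $S$ has a circumference vector $v_C$, defined up to sign. Let $a_C$ be the area of its preimage in $X$. An *orbit* is a pair $o=(C,r)$ with a nonzero integer $r$, and we put

$$v_o=rv_C,\qquad l_o=|v_o|,\qquad a_o=a_C .$$

The points of $X$ that lie on a closed geodesic with displacement $v$ then cover the area $\sum_{v_o=v}a_o$.

We use the following published results.

(R1) On a fixed flat surface such as $X$ or $S$, there are $O(R^2)$ saddle connections and cylinders of length at most $R$ [13]. The same bound follows for orbits.

(R2) The orthonormal eigenfunctions of the Friedrichs Laplacian $H$ on $X$ satisfy $\sum_{|\sqrt{E_j}-k|\le1}|\Psi_j(x)|^2\lesssim k$, uniformly in $x$ and $k\ge1$ [14].

(R3) Let $\mathcal M$ be the space of flat spheres with the cone angles and area of $S$. They are quadratic differentials with $g-1$ zeros of order $d_i=1$ and $g+3$ poles of order $d_i=-1$. Without the area constraint, the $2g$ complex periods of the double cover are local coordinates. Their Lebesgue measure induces an $SL(2,\mathbb R)$-invariant probability measure $\mu$ on $\mathcal M$. It is ergodic for the geodesic flow [15], and hence for the horocycle flow. The same holds on connected finite covers of $\mathcal M$.

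(R4) The Siegel–Veech formula [16] states that

$$\int_{\mathcal M}\sum_{C,\pm}a_C^{\,j}\,\psi(\pm v_C)\,d\mu=c_j\int\psi\,d^2v,\qquad j=1,2, \tag{1}$$

with constants $c_j$. In our normalization $c_1=4c_{\rm area}$, and Theorem 3 of Ref. [17] gives

$$c_{\rm area}=-\frac1{8\pi^2}\sum_i\frac{d_i(d_i+4)}{d_i+2}=\frac{g+8}{6\pi^2}. \tag{2}$$

(R5) Let $\nu_R$ be the distribution in $\mathcal M$ obtained by rotating $S$ through a uniformly distributed angle and applying $\mathrm{diag}(R,1/R)$. Its limits as $R\to\infty$ are horocycle-invariant probability measures [16]. For almost every polygon of class (a), $\nu_R\to\mu$ (Chaika's Theorem C.1 in Ref. [18]).

(R6) There are countably many $GL^+(2,\mathbb R)$ orbit closures, each given locally by real linear equations in the periods. For every surface, the averages of $\nu_R$ over $\ln R$ converge to the natural measure on its orbit closure [19].

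(R7) The rank of an orbit closure is half the dimension of the image of its tangent space in $H^1(X,\mathbb C)$. If the rank is at least $g/2+1$, the closure is a component of a stratum or the locus of all double covers of a stratum of quadratic differentials. Moreover, its surfaces are not all translation covers of surfaces of lower genus (Theorem 1.1 and Lemma 2.1 of Ref. [20]).

## III. Level Statistics

For a real window function $f$, the fluctuation of the level number is

$$\delta N_f(\varepsilon)=\sum_\alpha f\Big(\frac{\varepsilon_\alpha-\varepsilon}{L}\Big)-L\int f .$$

We call $f$ *smooth* if $\hat f(\tau)=\int f(y)e^{iy\tau}dy$ is infinitely differentiable and has compact support. The wave number $k$ and the length $T$ of the orbits that the window resolves are

$$k=\sqrt{4\pi\varepsilon/A},\qquad T=\frac{Ak}{2\pi L}.$$

**Theorem 1.** *For every $\Omega$, every smooth $f$, every $\eta>0$ and $1\le T\le k^{1/3}$,*

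$$\delta N_f=\frac{L}{4A}\sqrt{\frac2{\pi k}}\sum_o\frac{a_o}{\sqrt{l_o}}\,\mathrm{Re}\Big[\hat f(l_o/T)\,e^{i(kl_o-\pi/4)}\Big]+O(k^\eta T^2). \tag{3}$$

The sum is that of Richens and Berry [1]. The new part is the error bound.

Now fix an infinitely differentiable probability density $W$ supported in $[1,2]$. Let $\langle\cdot\rangle$ be the average with weight $W(\varepsilon/\varepsilon_0)\,d\varepsilon/\varepsilon_0$ at fixed $L$, and let $k_0,T_0$ be the values of $k,T$ at $\varepsilon_0$. For any fixed $\eta>0$ we consider the limit

$$\varepsilon_0\to\infty,\qquad L\ge\varepsilon_0^{2/5+\eta},\qquad L/\sqrt{\varepsilon_0}\to0 . \tag{4}$$

Thus $T_0\to\infty$ and $T_0\lesssim k_0^{1/5-2\eta}$. This range lies below the saturation scale, where chaotic billiards are expected to follow Wigner statistics [3].

**Theorem 2.** *For almost every polygon in each class, and for every smooth $f$, we have in the limit (4)*

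$$\frac{\langle\delta N_f^2\rangle}{L}\to\chi\int f^2,\qquad
\chi=\begin{cases}\dfrac{g+8}{9g}&\text{in classes (a) and (b)},\\[3mm]\dfrac{n^2+6n+3}{18n}&\text{in class (c)}.\end{cases} \tag{5}$$

*In class (b), $T_0$ must avoid a set of zero logarithmic density that depends only on the polygon.*

| $g$ | 2 | 4 | 10 | 20 | 50 | 100 | $\infty$ |
|---|---|---|---|---|---|---|---|
| (a), (b) | 0.556 | 0.333 | 0.200 | 0.156 | 0.129 | 0.120 | 1/9 |
| (c) | 0.556 | 0.556 | 0.852 | 1.398 | 3.059 | 5.835 | $\infty$ |

Table I. Values of $\chi$ from Eq. (5).

The usual measures have sharp edges. The number variance $\Sigma^2(L)$ is $\langle\delta N_f^2\rangle$ for the indicator function of $[-\frac12,\frac12]$. With the staircase $N(\varepsilon)$, the rigidity is

$$\Delta_3(L)=\Big\langle\min_{r_1,r_2}\int_{-1/2}^{1/2}[N(\varepsilon+Ly)-r_1-r_2y]^2dy\Big\rangle .$$

**Corollary.** *Under the conditions of Theorem 2,*

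$$\liminf\frac{\Sigma^2(L)}L\ge\chi,\qquad\liminf\frac{\Delta_3(L)}L\ge\frac\chi{15}>\frac1{135}. \tag{6}$$

## IV. Wave Packets

We prove Theorem 1 by writing the trace as an integral over wave packets. The return amplitude of a packet can be computed either forwards or backwards in time. Diffraction therefore matters only if the packet meets a cone point in *both* directions. Such packets lie close to saddle connections, and there are few of them.

By rescaling, we may assume that $\hat f$ is supported in $[-1,1]$. Put $F(E)=f(T(E-k^2)/2k)$. The eigenfunctions of $\Omega$ are those of $H$ that are even (Neumann) or odd (Dirichlet) under both reflections of $X$. Hence

$$\sum_\alpha F(E_\alpha)=\frac14\sum_\gamma\pm\,\mathrm{Tr}\,\gamma F(H), \tag{7}$$

where $\gamma$ runs over the identity (with sign $+$), the two reflections and their product. A term is called *negligible* if it is $O(k^{-N})$ for all $N$. It suffices to obtain the error $k^{4\eta}T^2$ for small $\eta$.

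**(i) Decomposition of the trace.** Set

$$\sigma=\sqrt{T/k},\qquad\rho=k^\eta\sigma .$$

Let $X'$ consist of the points farther than $\rho$ from all cone points. Choose a radial $w\in C_c^\infty$ supported in the unit disc, with $\|w\|_2=1$. For $x\in X'$ and $p\in\mathbb R^2$, define

$$\varphi(x+y)=\sigma^{-1}w(y/\sigma)\,e^{ip\cdot y}.$$

By Plancherel's theorem, $\iint|\varphi\rangle\langle\varphi|\,d^2x\,d^2p/(2\pi)^2$ is multiplication by a function with values in $[0,1]$. This function equals 1 farther than $2\rho$ from the cone points. Using (R2) on the remaining discs, we get

$$\mathrm{Tr}\,\gamma F(H)=\int_{X'}\int\langle\gamma\varphi,F(H)\varphi\rangle\frac{d^2p\,d^2x}{(2\pi)^2}+O(k\rho^2),$$

with $k\rho^2=k^{2\eta}T$. Since $\gamma$ commutes with $H$, the integrand is at most $\langle\varphi,|F|(H)\varphi\rangle$ in modulus.

Differentiation gives $\|(H-p^2)^N\varphi\|\lesssim((|p|+k)/\sigma)^N$. By Chebyshev's inequality for the spectral measure of $\varphi$, the integrand is $O\big((\sigma||p|-k|)^{-N}\big)$ outside the shell

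$$\big||p|-k\big|\le k^\eta/\sigma .$$

Those momenta are thus negligible, and the same holds for the Laplacian $H_0$ of the plane. We write $\theta=p/|p|$. The shell has measure $O(k^{1+\eta}/\sigma)$ per unit angle.

**(ii) Free propagation.** The *tube* of length $s$ is the open $\rho$-neighborhood of the segment $[0,s]\theta$ in the plane. Let $s_+$ be the supremum of the lengths for which the chart at $x$ extends to a local isometry from the tube into $X$ that avoids the cone points. Define $s_-$ in the same way with $-\theta$, and put $s_*=\max(s_+,s_-)$.

Let $V(x)$ consist of $0$ and the displacements $v$, $|v|\le3T$, of the closed geodesics through $x$. Note that $V(x)=-V(x)$. Let $\varphi_v$ be the planar packet translated by $v$. We claim that for $s\le T$, $s_*\ge2s$ and $|t|\le s/2k$,

$$\langle\varphi,e^{-itH}\varphi\rangle=\sum_{v\in V(x)}\langle\varphi_v,e^{-itH_0}\varphi_0\rangle+\text{negligible}. \tag{8}$$

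Both sides are conjugated under $t\to-t$. It therefore suffices to treat the time direction with the longer tube, say $t\ge0$ and $s_+\ge2s$.

Since $t\le\sigma^2/2$, the planar solution decays rapidly on the scale $\sigma$ around the point $2tp$, which lies on $[0,2s]\theta$. Cut it off at distance $\rho/2$ from this segment, and map it to $X$ by summing over preimages. The number of preimages is polynomially bounded, so the result solves the Schrödinger equation up to a negligible error. By Duhamel's formula it differs negligibly from $e^{-itH}\varphi$.

The overlap with $\varphi$ is now a sum over the preimages $v$ of $x$ in the tube. As the tube is convex, these are exactly the elements of $V(x)$ that lie in it. The other elements of $V(x)$ contribute negligibly. This proves Eq. (8).

Let $h$ have a bounded Fourier transform supported in $[-1,1]$, and put $h_s(E)=h(s(E-k^2)/2k)$. Then $h_s(H)$ is an integral of $e^{-itH}$ over $t=\tau s/2k$, $|\tau|\le1$. Each term of Eq. (8) is at most 1 in modulus. It is negligible unless $|v-\tau sp/k|\le\rho$, which confines $\tau$ to an interval of length $O(\rho/s)$. Up to negligible terms, it follows that

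$$|\langle\varphi,h_s(H)\varphi\rangle|\lesssim\frac\rho s\,n_s(x,\theta)\qquad\text{if }s_*\ge2s, \tag{9}$$

where $n_s$ counts the $v\in V(x)$ within distance $\rho$ of $[-2s,2s]\theta$. The planar sum $\sum_v\langle\varphi_v,h_s(H_0)\varphi_0\rangle$ obeys the same bound without any condition on $s_*$.

Take for $h$ the convolution of $\sin^2(y/2)/y^2$ with $1/(1+y^2)$. Then $|F|\lesssim h_s$ for all $s\le T$, so Eq. (9) also bounds $\langle\varphi,|F|(H)\varphi\rangle$.

**(iii) Blocked packets.** If $s_+$ and $s_-$ are finite, each of the two tubes has a cone point on its far cap. Their union is convex, so it contains a saddle connection of length $l\le s_++s_-+2\rho$. This connection passes within $\rho$ of $x$, and its direction is within $O(\rho/l)$ of $\theta$. In particular $s_*\ge\ell/3$ for large $k$, where $\ell$ is the length of the shortest saddle connection.

Let $B_s=\{(x,\theta):s_*<4s\}$. We show that

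$$\int_{B_s}n_s\,d^2x\,d\theta\lesssim\rho^2s^2\qquad(\ell/12\le s\le T). \tag{10}$$

First consider the term $v=0$. Each saddle connection accounts for a measure $O(l\rho\cdot\rho/l)=O(\rho^2)$. By (R1), only $O(s^2)$ of them occur.

Next let $v$ wind $r$ times around a cylinder of $X$ with circumference $l$, where $rl\le3s$. The angle between $\theta$ and the cylinder is $O(\rho/rl)$. Since the tubes of length $4s$ do not stay inside the cylinder, $x$ is within $O(s\rho/rl)$ of its boundary. These conditions define a set of measure $O(\rho^2s/r^2l)$. By (R1), $\sum_{l\le3s}1/l\lesssim s$, and Eq. (10) follows.

We call a packet *blocked* if $s_*<2T$. We sort these packets into the classes $2s\le s_*<4s$ with $s=T/2,T/4,\dots$. By Eqs. (9) and (10), their total contribution is, for every $\gamma$,

$$\lesssim\frac{k^{1+\eta}}\sigma\sum_s\frac\rho s\,\rho^2s^2\lesssim k^{4\eta}T^2 .$$

Their planar sums obey the same bound, by Eq. (10) with $s=T$.

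**(iv) The terms $\gamma\ne1$.** For unblocked packets, we use the construction in (ii). The overlap with $\gamma\varphi$ is negligible unless $\gamma$ changes $p$ by at most $k^\eta/\sigma$ and the tube contains a preimage of $\gamma x$. The first condition excludes the rotation.

For the reflection in the horizontal sides, it forces $\theta$ to be within $O(\rho/T)$ of the horizontal. To reach $\gamma x$, the tube of length $2T$ must cross a horizontal side. Thus $x$ is within $O(\rho)$ of one of finitely many horizontal segments. These $(x,\theta)$ have measure $O(\rho^2/T)$. Each contributes $O(\rho)$, by Eq. (9) with a small fixed $s$. The total is $O(k^{4\eta})$, and the other reflection is treated in the same way.

**(v) The term $\gamma=1$.** By (ii) and (iii), we may replace the integrand by $\sum_{v\in V(x)}\langle\varphi_v,F(H_0)\varphi_0\rangle$ for all packets. The integral over $p$ turns each term exactly into the planar kernel

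$$K(|v|)=\frac1{4\pi}\int_0^\infty F(E)\,J_0(|v|\sqrt E)\,dE .$$

Since $|K|\lesssim k/T$, extending the $x$-integral from $X'$ to $X$ costs $O(\rho^2T^2k/T)=O(k^{2\eta}T^2)$. Equation (7) becomes

$$\sum_\alpha F(E_\alpha)=AK(0)+\frac14\sum_{l_o\le3T}a_oK(l_o)+O(k^{4\eta}T^2).$$

Here $AK(0)=L\int f$ up to a negligible term. For $E=k^2+2ky/T$ we have $\sqrt E=k+y/T+O(y^2/kT^2)$. The asymptotic form of $J_0$ then gives, for $\ell\le l\le3T$,

$$K(l)=\frac LA\sqrt{\frac2{\pi kl}}\,\Big\{\mathrm{Re}\big[\hat f(l/T)e^{i(kl-\pi/4)}\big]+O(1/k)\Big\}.$$

By (R1), these last errors add up to $O(1)$. This proves Theorem 1.

## V. Distribution of Periodic Orbits

We need a sum rule for $a_o^2$ and a bound on pairs of orbits with nearly equal lengths.

**(i) Equidistribution.** Throughout this section, $R\to\infty$ along values for which $\nu_R\to\mu$. By (R5), this is no restriction for almost every polygon of class (a) and almost every cell of class (c).

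In class (b), we first bound the rank by deforming the polygon, as in Ref. [21]. Each side of $\Omega$ lifts to a closed curve on $X$, so the periods determine the side lengths. The horizontal lengths enter their real parts and the vertical lengths their imaginary parts. These two parts lie in opposite eigenspaces of a reflection acting on $H^1(X,\mathbb R)$.

Suppose that an orbit closure contains a subset of the family of positive measure. By (R6), its tangent space contains both kinds of deformations and has complex dimension at least $g+2$. Hence (R7) applies. If the closure is a locus of double covers, its involution must be the rotation of $X$, since otherwise their product would make all its surfaces translation covers. In both cases of (R7), the closure therefore has the full dimension $2g$ and corresponds to all of $\mathcal M$. By countability, this holds for almost every member of the family.

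We now use an argument of Forni [22]. Regard $\nu_R$ as a random measure, with $\ln R$ uniform in a growing interval. Every limit distribution is supported on horocycle-invariant measures, and by (R6) its mean is $\mu$. Since $\mu$ is ergodic, the distribution is concentrated at $\mu$. Thus $\nu_R\to\mu$ outside a set of zero logarithmic density. Solan [23] has announced a result that should remove this exceptional set; we do not use it.

**(ii) Crossing cylinders.** If two nonparallel cylinders $C,C'$ intersect, a closed geodesic of $C'$ crosses the full width of $C$. Hence $|v_C\times v_{C'}|\ge a_C/2$. On the other hand, a sphere with $2g+2$ singular points carries at most $2g-1$ disjoint cylinders. Dividing an arc of directions of length $\beta$ into pieces shorter than $a/2R^2$, we obtain

$$\#\{C:\ a_C\ge a,\ |v_C|\le R,\ \text{direction in the arc}\}\lesssim1+\beta R^2/a , \tag{11}$$

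uniformly on $\mathcal M$.

**(iii) The sum rule.** Let $\psi$ be continuous with compact support in the open upper half-plane. By Eq. (11), cylinders with $a_C\le a$ contribute $O(a)$ to $\sum a_C^2\psi(\pm v_C)$, uniformly on $\mathcal M$. This sum is therefore a bounded continuous function, and its $\nu_R$-integral tends to $c_2\int\psi$.

As in Ref. [16], the average of $\psi(\mathrm{diag}(R,1/R)v)$ over rotations of $v$ is $R^{-2}[J(|v|/R)+o(1)]$, where $J(y)=(2\pi y)^{-1}\int\psi(x,y)\,dx$. Every $J\in C_c(0,\infty)$ arises in this way. The repetition number $r$ brings a factor $r^{-2}$, and large $r$ are controlled by (R1). Thus

$$R^{-2}\sum_oa_o^2\,J(l_o/R)\to\zeta(2)\,c_2\int J(|v|)\,d^2v . \tag{12}$$

The ratio $c_2/c_1$ follows from the distribution of cylinder areas, found for translation surfaces by Vorobets [24]. We derive the version needed here. Consider surfaces of arbitrary area with a marked cylinder $C$. Take a vector that crosses $C$ as one period coordinate. The other $2g-1$ coordinates describe the complement, of area $b$, and include $v_C$.

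The twist and height of $C$ vary freely. Integrating over the twist turns the first coordinate into a multiple of $da_C$. The measure induced on $(v_C,b)$ by the other coordinates is $SL(2,\mathbb R)$-invariant and homogeneous of degree $4g-2$. It is therefore proportional to $d^2v\;b^{2g-3}db$. At fixed total area, the fraction $z=a_C/4A$ thus has a density proportional to $(1-z)^{2g-3}$, and

$$\frac{c_2}{c_1}=4A\,\frac{\int_0^1z^2(1-z)^{2g-3}dz}{\int_0^1z(1-z)^{2g-3}dz}=\frac{4A}g .$$

Equation (2) gives $\zeta(2)c_1=(g+8)/9$. The constant in Eq. (12) is therefore

$$\zeta(2)c_2=4A\chi,\qquad\chi=\frac{g+8}9\cdot\frac1g . \tag{13}$$

Two comparisons with earlier work are possible. For $g=2$, the constant $\zeta(2)c_1/4=0.278$ agrees with the value $b_0\simeq0.27$ found numerically in Ref. [4]. For a generic barrier (orders $2,-1,\dots,-1$ and five periods), the same two factors are formally $5/4$ and $2/5$. Their product $1/2$ is the limit $q\to\infty$ of the result of Ref. [7].

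**(iv) Periodic combs.** Here $S$ and the orbits $o$ refer to the cell, for which Eq. (13) gives $5/9$. Folding the comb onto the cell defines an $n$-sheeted cover of $S$. It is branched at the four poles that are the ends of the outer vertical sides. Call the fifth pole $P$.

Topologically, this is the cover obtained by folding a row of $n$ rectangles. Let $\Lambda\cong\mathbb Z^2$ be the lattice of the torus branched over the four poles. The sheets are then labeled by $\Lambda/\Lambda_n\cong\mathbb Z/n$, for a sublattice $\Lambda_n$. A loop around one branch point acts as $j\mapsto\text{const}-j$, with exactly one fixed sheet. A simple loop around two of them acts as translation by a primitive vector of $\Lambda$.

Let $m_o$ be the number of sheets fixed by $o$. Equation (3) for the comb is a sum over the orbits of the cell, with $a_o$ replaced by $m_oa_o$. We therefore need the mean of $m_o^2$.

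Deforming $S$ together with its cover gives a connected finite cover of $\mathcal M$. Any limit of the lifted measures $\nu_R$ projects to $\mu$. It is thus absolutely continuous, as well as horocycle-invariant, and by (R3) it is the lift of $\mu$. In Eq. (12) we may consequently average $m_o^2$ at fixed $S$ and $C$ over all images of the cover under the mapping class group, and over $r\ge1$ with the weights $r^{-2}/\zeta(2)$.

In this average, $P$ is uniformly distributed among the five poles. Given $P$, the sublattice $\Lambda_n$ is uniformly distributed among those with quotient $\mathbb Z/n$, since $SL(2,\mathbb Z)$ permutes them transitively. By the Gauss–Bonnet theorem, the side of $C$ that does not contain the zero contains exactly two poles. There are two cases.

- With probability $2/5$, one of the two is $P$. Then $m_o=1$ for odd $r$ (weight $3/4$) and $m_o=n$ for even $r$ (weight $1/4$).
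- With probability $3/5$, the orbit acts as translation by $r$ times a primitive vector. Then $m_o=n$ if this multiple lies in $\Lambda_n$, and $m_o=0$ otherwise. The $r$-fold multiples of primitive vectors have density $r^{-2}/\zeta(2)$ in $\Lambda$. The averaged probability of $m_o=n$ is therefore the density $1/n$ of $\Lambda_n$.

Hence

$$\overline{m_o^2}=\frac25\cdot\frac{3+n^2}4+\frac35\,n=\frac{n^2+6n+3}{10}.$$

The area $A$ of the comb is $n$ times that of the cell. So Eq. (12) holds for the weights $m_oa_o$ with the constant $4A\chi$, where $\chi=5\,\overline{m_o^2}/9n$. This is the value in Eq. (5).

**(v) Nearly equal lengths.** Let $O_+$ be the set of orbits with $v_o$ in the open first quadrant. We show that, for almost every polygon,

$$\sum_{\substack{o\ne o'\in O_+,\ \ l_o,\,l_{o'}\le R\\ |l_o-l_{o'}|\le R^{-5-3\eta}}}\frac{a_oa_{o'}}{\sqrt{l_ol_{o'}}}=o(R). \tag{14}$$

Since $m_o\le n$, the bound for a cell implies the bound for its combs. We call a pair *close* if $|v_o-v_{o'}|\le R^{-1-\eta}$, and *distant* otherwise.

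*Distant pairs.* Stretch the polygon horizontally by a factor $\lambda\in[1,2]$. This preserves each family and all orbits. If $v_o=(\xi,\upsilon)$ and $v_{o'}=(\xi',\upsilon')$ at $\lambda=1$, then

$$l_o^2-l_{o'}^2=\lambda^2D_1+D_2,\qquad D_1=\xi^2-\xi'^2,\qquad D_2=\upsilon^2-\upsilon'^2 .$$

All four components are positive, so $|D_1|+|D_2|\ge|v_o-v_{o'}|^2\gtrsim R^{-2-2\eta}$.

The set of $\lambda$ with $|\lambda^2D_1+D_2|\le\delta$ has measure $O(\delta/(|D_1|+|D_2|))$. Here $\delta\lesssim R^{-4-3\eta}$, so each pair enters Eq. (14) on a set of measure $O(R^{-2-\eta})$. By (R1), the weights of all pairs add up to $O(R^3)$. The $\lambda$-integral of the distant part is therefore $O(R^{1-\eta})$.

After division by $R$, this is summable over $R=2^j$. The distant part is thus $o(R)$ for almost every $\lambda$; intermediate values of $R$ only change constants. By Fubini's theorem it is $o(R)$ for almost every polygon.

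*Close pairs.* For large $R$, the two orbits belong to different cylinders, and each cylinder supplies at most one partner of a given $o$. The partners lie in an arc of length $O(R^{-1-\eta}/l_o)$ and have length at most $2l_o$. By Eq. (11), only $O(1+R^{-\eta}/a)$ of them have areas in $[a,2a]$. Summing over dyadic $a\ge R^{-3}$, and using (R1) for smaller areas, we find for every fixed $\kappa>0$

$$\sum_{o'\text{ close to }o,\ a_{o'}\le\kappa}a_{o'}\lesssim\kappa+o(1).$$

In particular, the partners of $o$ have total area $O(1)$. Together with (R1), this shows that pairs with a member of area below $\kappa$, length below $\kappa R$ or repetition number above $1/\kappa$ contribute $O(\kappa R)+o(R)$. It remains to show that, for fixed $\kappa$, there are only $o(R^2)$ other close pairs.

For a surface in $\mathcal M$, let $\Phi_\delta$ count the pairs of orbits from different cylinders with areas at least $\kappa$, repetition numbers at most $1/\kappa$, lengths at most 3 and $|v_o-v_{o'}|\le\delta$. This function is upper semicontinuous, and it is bounded by Eq. (11).

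For a set of rotations of measure $\gtrsim R^{-2}$, the matrix $\mathrm{diag}(R,1/R)$ turns one of our pairs into a pair counted by $\Phi_\delta$. Their number is therefore $\lesssim R^2\int\Phi_\delta\,d\nu_R$. Letting $R\to\infty$ and then $\delta\to0$, we need only show that $\Phi_0=0$ almost everywhere.

Suppose that $rv_C=r'v_{C'}$ on a set of positive measure. The periods are coordinates, so the lifted core curves satisfy $r[c]=r'[c']$ in homology. An arc between two branch points lifts to a closed curve, whose intersection number with $c$ is odd exactly when $C$ separates the two points. Both sides of $C$ contain branch points. Hence $[c]\ne0$, and $[c]$ is primitive because $c$ is simple.

The same holds for $c'$, so $[c]=\pm[c']$. Thus $C$ and $C'$ divide the branch points in the same way. Being parallel, their cores are disjoint, and they bound an annulus without singular points. This means $C=C'$, a contradiction. Equation (14) is proved.

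## VI. Variance and Rigidity

**(i) Proof of Theorem 2.** In the limit (4), the error in Eq. (3) is $o(\sqrt L)$, since $L$ is of order $k/T$ and $k^\eta T^{5/2}=o(k^{1/2})$.

There are finitely many horizontal and vertical cylinders. Each of them, with its repetitions, has mean square $O(L^2k_0^{-1}\ln T_0)=o(L)$ and can be dropped. By the reflection symmetry of $X$, the rest of the sum is four times the sum over $O_+$.

We square this sum and average. The amplitudes vary smoothly on the scale $k_0$. Repeated integration by parts therefore removes the terms with phases $k(l_o+l_{o'})$. It also removes those with phases $k(l_o-l_{o'})$ when $|l_o-l_{o'}|>R^{-5-3\eta}$, where $R$ is a fixed multiple of $T_0$ that exceeds all contributing lengths. Indeed, $k_0R^{-5-3\eta}\gtrsim k_0^{9\eta}$.

By Eq. (14), the other off-diagonal terms give $o(L^2T_0/k_0)=o(L)$. We are left with

$$\langle\delta N_f^2\rangle=\Big\langle\frac{L^2}{\pi kA^2}\sum_{o\in O_+}\frac{a_o^2}{l_o}\,|\hat f(l_o/T)|^2\Big\rangle+o(L).$$

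We evaluate the sum by Eq. (12) with the constant $4A\chi$, using (R1) for $l_o\ll T$. Up to $o(T)$, it equals

$$2\pi A\chi T\int_0^\infty|\hat f|^2=2\pi^2A\chi T\int f^2 .$$

Inserting $T=Ak/2\pi L$ gives Eq. (5).

**(ii) Proof of the Corollary.** Let $f$ be bounded with compact support, and let $b\ge0$ be a smooth window with $\int b=1$. Then $f*b$ is smooth, and Jensen's inequality gives

$$\delta N_{f*b}(\varepsilon)^2\le\int b(y)\,\delta N_f(\varepsilon+Ly)^2\,dy .$$

Integrate this with a weight $W_1\in C_c^\infty$ that satisfies $0\le W_1<W$ on its support. For $|y|\le\varepsilon_0^{1/4}$ we have $Ly=o(\varepsilon_0)$, so the shifted weight is still below $W$. Larger $y$ are negligible, since $N(\varepsilon)\lesssim1+|\varepsilon|$. Theorem 2 gives

$$\liminf\frac{\langle\delta N_f^2\rangle}L\ge\chi\int(f*b)^2\int W_1 .$$

Letting $b$ tend to a delta function and $W_1$ to $W$, we obtain the lower bound $\chi\int f^2$. This proves the statement for $\Sigma^2$.

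For $\Delta_3$, expand $N(\varepsilon+Ly)$ in the orthonormal Legendre polynomials $P_j$ on $[-\frac12,\frac12]$. The linear fit removes $j=0$ and $j=1$. Hence

$$\Delta_3=\sum_{j\ge2}\langle\delta N_{f_j}^2\rangle,\qquad f_j(y)=\int_y^{1/2}P_j,$$

where $f_j$ is set to zero outside the interval and $\int f_j=0$ for $j\ge2$. Parseval's identity gives $\sum_{j\ge0}\int f_j^2=1/2$. The terms $j=0$ and $j=1$ are $1/3$ and $1/10$, so the others add up to $1/15$. Fatou's lemma now gives Eq. (6).

## VII. Conclusions

For almost every right-angled billiard, the compressibility in the range (4) is $\chi=(g+8)/(9g)$. Equation (13) shows why it stays finite. The area-weighted mean share of the surface taken by one family of periodic orbits decreases like $1/g$, but the total area of all families grows like $g+8$. Increasing the genus number therefore lowers $\chi$, in line with the trend seen in Ref. [2], but only to $1/9$. On these scales, a deviation of $\Delta_3$ from the Wigner curve persists at every $g$.

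The genus number alone does not fix the statistics. In a periodic comb, a finite fraction of the orbits has $n$ copies of equal length, which contribute coherently. As a result, $\chi$ grows like $g/18$ and exceeds the Poisson value from $n=13$ on.

These results concern the continuum problem at high energy and fixed $g$. They do not determine the spacing distribution or the behavior at fixed $L$, and for sharp windows we have proved only the lower bounds (6). Theorem 1 also holds for commensurate side lengths, such as those of the lattice models in Ref. [2], but Theorem 2 makes no statement about them. The bound (10) ceases to be small near $T=k^{1/3}$, so we expect that longer times require an explicit treatment of multiple diffraction.

## References

[1] P. J. Richens and M. V. Berry, Physica D **2**, 495 (1981).

[2] Y. Hlushchuk and S. Russ, *Level statistics and eigenfunctions of pseudointegrable systems: dependence on energy and genus number*, arXiv:nlin/0307054.

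[3] M. V. Berry, Proc. R. Soc. London A **400**, 229 (1985).

[4] D. Biswas, Phys. Rev. E **54**, R1044 (1996), arXiv:chao-dyn/9608017.

[5] E. Bogomolny, O. Giraud and C. Schmit, Commun. Math. Phys. **222**, 327 (2001).

[6] J. Wiersig, Phys. Rev. E **65**, 046217 (2002).

[7] O. Giraud, Commun. Math. Phys. **260**, 183 (2005), arXiv:nlin/0503067.

[8] E. Bogomolny, J. Phys. A **55**, 024001 (2022).

[9] Č. Lozej and E. Bogomolny, arXiv:2405.05783.

[10] E. Bogomolny, N. Pavloff and C. Schmit, Phys. Rev. E **61**, 3689 (2000).

[11] L. Hillairet, J. Funct. Anal. **226**, 48 (2005).

[12] C. P. Hughes and Z. Rudnick, Int. Math. Res. Not. **2004**, 637.

[13] H. Masur, Ergodic Theory Dynam. Systems **10**, 151 (1990).

[14] M. D. Blair, G. A. Ford and J. L. Marzuola, Rev. Mat. Iberoam. **34**, 1071 (2018).

[15] H. Masur, Ann. of Math. **115**, 169 (1982); W. A. Veech, Ann. of Math. **124**, 441 (1986).

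[16] W. A. Veech, Ann. of Math. **148**, 895 (1998); A. Eskin and H. Masur, Ergodic Theory Dynam. Systems **21**, 443 (2001).

[17] A. Eskin, M. Kontsevich and A. Zorich, Publ. Math. IHÉS **120**, 207 (2014).

[18] J. S. Athreya, A. Eskin and A. Zorich, with an appendix by J. Chaika, Ann. Sci. Éc. Norm. Supér. **49**, 1311 (2016).

[19] A. Eskin, M. Mirzakhani and A. Mohammadi, Ann. of Math. **182**, 673 (2015).

[20] P. Apisa and A. Wright, Ann. of Math. **198**, 657 (2023), arXiv:2102.06567.

[21] M. Mirzakhani and A. Wright, Duke Math. J. **167**, 1 (2018).

[22] G. Forni, Ergodic Theory Dynam. Systems **41**, 2782 (2021).

[23] O. N. Solan, arXiv:2612.43621.

[24] Ya. Vorobets, Contemp. Math. **385**, 205 (2005).
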